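\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[margin=2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\freeprod}{\mathop{\ast}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\coker}{coker}

\title[Kirchberg algebras from free Cantor actions]{Every UCT Kirchberg algebra is the crossed product of a free Cantor action}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L05, 46L55, 37B05}
\keywords{Kirchberg algebra; principal groupoid; free action; $C^*$-diagonal}

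\begin{document}

\begin{abstract}
We construct a single countable group $\Gamma$ such that every unital UCT Kirchberg algebra is the crossed product of a free, minimal, amenable action of $\Gamma$ on the Cantor set. Every nonunital one arises in the same way from the noncompact Cantor set. In particular, every UCT Kirchberg algebra has an ample principal groupoid model, and we show that it has continuum many. The homology of the action can be prescribed in all degrees.
\end{abstract}

\maketitle

\section{Introduction}

A free action of a discrete group on the Cantor set is among the most restrictive dynamical models that a $C^*$-algebra can have: the associated groupoid is principal, it is ample, and it is a transformation groupoid. The purpose of this paper is to show that all unital Kirchberg algebras in the UCT class have such a model, and that one group suffices for all of them.

R{\o}rdam and Sierakowski \cite{RS} proved that each nonamenable exact countable group has a free Cantor action whose crossed product is a Kirchberg algebra. Families with known $K$-theory were found in \cite{ElSi,Suz}, but the range of possible crossed products was left open. Brown, Clark, Sierakowski and Sims \cite{BCSS} considered the larger class of principal groupoids. Their main theorem \cite[Theorem~5.5]{BCSS} turns a minimal, amenable, ample, principal groupoid into a purely infinite one with the same $K$-theory, provided that it has a suitable automorphism. They obtained ample principal models for Kirchberg algebras whose $K$-groups come from certain dimension groups other than $\ZZ$. Ample principal models for the Cuntz algebras $\mathcal{O}_n$ with $n<\infty$ followed in \cite{SW,ES1}. Recently Evington and Sibbel \cite{ES2,ES3}, and Oyetunbi and Yang \cite{OY}, showed that every UCT Kirchberg algebra has a principal \'etale model with finite-dimensional unit space. Both constructions use a minimal homeomorphism of an infinite compact space with the $K$-theory of a point \cite{DPS}. Such a space is connected, and the resulting groupoids are not ample. As far as we know, no ample principal model was available even for $\OO_\infty$.

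Which classifiable $C^*$-algebras have the form $C(X)\rtimes_r\Gamma$ is Problem~XLV of \cite{STW}. For Kirchberg algebras this was open even with no freeness or dimension requirement. Groups acting on trees give all the stable UCT Kirchberg algebras \cite{Wu} and many unital ones; see \cite{MWY} and \cite[Remark~7.7]{BK}. Curda, Hua and Slutsky \cite{CHS} have just obtained $\OO_\infty$ from a topologically free action of an acyclic group on the Hilbert cube.

Our main result, Theorem~\ref{thm:main}, settles both realisation problems. \emph{There is a countable group $\Gamma$ such that every UCT Kirchberg algebra $A$ is isomorphic to $C_0(X)\rtimes\Gamma$ for a free, minimal, amenable action, where $X$ is the Cantor set if $A$ is unital and the noncompact Cantor set otherwise.} We deduce that $A$ has continuum many pairwise nonconjugate $C^*$-diagonals with spectrum $X$, and that the conclusions of \cite[Theorem~5.5]{BCSS} can be reached without an automorphism.

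As in \cite{BCSS,SW,ES3}, we remove isotropy by twisting with a transformation that has no fixed points. A Cantor set cannot have the $K$-theory of a point, but a group action on it can have the homology of a point. We build such an action, with one group element acting without fixed points, and use it in place of the homeomorphism of \cite{DPS}. Twisting by it removes all existing isotropy and leaves the homology unchanged. It also enlarges the group, which creates new isotropy, so we repeat the process and pass to the limit. Acyclic groups and infinite products are used to a similar end in the model for the Jiang--Su algebra in \cite{CHS}.

Section~\ref{sec:prelims} contains background. In Section~\ref{sec:amalgam} we glue Cantor actions along finite sets to obtain an action of the free product of their groups, and we compute its homology. Section~\ref{sec:Y} uses this to build the action just described, and Section~\ref{sec:free} carries out the twisting. In Section~\ref{sec:homology} we show that every sequence of countable abelian groups is the homology of a free, minimal, amenable Cantor action of one fixed group. The results about Kirchberg algebras are proved in Section~\ref{sec:kirchberg}.

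\section{Preliminaries}\label{sec:prelims}

All groups are countable and discrete. We write $\Omega$ for the Cantor set; the noncompact Cantor set is $\Omega\times\NN$.

\subsection{Actions and \texorpdfstring{$C^*$}{C*}-algebras}

Let $\Gamma$ act on a compact metrisable space $X$. The action is amenable if and only if $C(X)\rtimes_r\Gamma$ is nuclear \cite[Theorem~4.4.3]{BO}. In that case full and reduced crossed products agree, and $(C(X)\otimes B)\rtimes_r\Gamma$ is nuclear for every unital nuclear $\Gamma$-$C^*$-algebra $B$ \cite[Theorem~4.3.4]{BO}. By \cite{Ren15}, amenability is also equivalent to the existence of Borel maps $m_n\colon X\to\Prob(\Gamma)$ such that
\begin{equation}\label{eq:borel}
\|m_n(gx)-g\,m_n(x)\|_1\to0\qquad\text{for all $g\in\Gamma$ and $x\in X$.}
\end{equation}

A \emph{system} $(\Gamma,X)$ will always mean an amenable action of a torsion-free group on a nonempty, compact, metrisable, totally disconnected space. A point is \emph{free} if its stabiliser is trivial. The system is \emph{free} if all points are free, which says that the ample groupoid $\Gamma\ltimes X$ is principal. It is \emph{topologically free} if the free points are dense. They then form a dense $G_\delta$, so if $X$ is a Cantor set, each nonempty open set meets uncountably many free orbits. Thus, given countably many nonempty open sets, we can choose a free point in each so that no two share an orbit. We do this without further comment.

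A system is \emph{contracting} if each nonempty open set contains a clopen set $U$ with $gU\subsetneq U$ for some $g\in\Gamma$. The crossed product of a free, minimal, contracting system is a unital UCT Kirchberg algebra: it is simple by \cite{AS}, purely infinite by \cite[Proposition~2.4]{AD}, and in the UCT class by \cite{Tu}.

\subsection{Homology and \texorpdfstring{$K$}{K}-theory}

For a system $(\Gamma,X)$ we put
\[
H_n(X):=H_n(\Gamma,C(X,\ZZ)),
\]
suppressing the group. This is the homology of $\Gamma\ltimes X$ studied in \cite{Mat}; our reference for group homology is \cite{Bro}. The group $H_0(X)$ is generated by the classes $[U]$ of the indicator functions of clopen sets $U$, and $[gU]=[U]$. We call the system \emph{acyclic} if $H_0(X)$ is infinite cyclic with generator $[X]$ and $H_n(X)=0$ for $n\ge1$.

\begin{lem}\label{lem:HK}
Let $(\Gamma,X)$ be a system with $H_n(X)=0$ for $n\ge2$, and let $A=C(X)\rtimes\Gamma$. Then
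\[
(K_0(A),[1_A],K_1(A))\cong(H_0(X),[X],H_1(X)).
\]
\end{lem}
\begin{proof}
The groupoid $\Gamma\ltimes X$ is second countable and ample, and has torsion-free isotropy. Being amenable, it satisfies the strong Baum--Connes conjecture \cite{Tu}. Under these hypotheses the main theorem of \cite{PY} (compare \cite[Section~6.10]{Kas}) provides a convergent spectral sequence
\[
E^2_{p,q}=H_p\big(\Gamma,K_q(C(X))\big)\Longrightarrow K_{p+q}(A).
\]
Its edge map $E^2_{0,0}\to K_0(A)$ is induced by the inclusion $C(X)\subseteq A$, and so sends $[X]$ to $[1_A]$. We have $E^2_{p,q}=H_p(X)$ for $q$ even and $E^2_{p,q}=0$ for $q$ odd. Only the columns $p=0,1$ are nonzero, so all differentials vanish, and each total degree contains at most one nonzero term.
\end{proof}

The product $(\Gamma_1\times\Gamma_2,X_1\times X_2)$ of two systems is a system. It is minimal, free or topologically free when both factors are, and contracting when one factor is. The abelian groups $C(X_i,\ZZ)$ are free, so if $H_*(X_2)$ is free abelian then the K\"unneth formula gives
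\begin{equation}\label{eq:kunneth}
H_*(X_1\times X_2)\cong H_*(X_1)\otimes H_*(X_2),\qquad [U_1\times U_2]\mapsto[U_1]\otimes[U_2].
\end{equation}

An \emph{extension} of $(\Gamma,X)$ is a system $(\Gamma',X')$ with $\Gamma\le\Gamma'$, together with a continuous $\Gamma$-equivariant surjection $X'\to X$. It induces an inclusion of reduced crossed products and a map $H_*(X)\to H_*(X')$ sending $[X]$ to $[X']$.

\begin{lem}\label{lem:limit}
Let $(\Gamma_n,X_n)$ be a sequence of systems, each an extension of the previous one. Put $\Gamma=\bigcup_n\Gamma_n$ and $X=\varprojlim X_n$. Then $(\Gamma,X)$ is a system and $H_*(X)=\varinjlim H_*(X_n)$. If every $(\Gamma_n,X_n)$ is minimal, or contracting, then so is $(\Gamma,X)$.
\end{lem}
\begin{proof}
The nuclear algebras $C(X_n)\rtimes_r\Gamma_n$ increase and have dense union in $C(X)\rtimes_r\Gamma$, so the action is amenable. The bar complex computing $H_*(X)$ is the direct limit of those computing the $H_*(X_n)$. The last statement holds because each nonempty open subset of $X$ contains the preimage of a nonempty open subset of some $X_n$.
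\end{proof}

Adapting a term from \cite{CRW}, we call a system $(\Gamma,X)$ \emph{compressible} if $X$ is a Cantor set, the action is minimal and topologically free, and there is a nonempty open set $W$ such that every nonempty open set contains a translate of $W$. The next lemma is a dynamical form of Cuntz's description of $K_0$ for purely infinite algebras \cite{Cu}.

\begin{lem}\label{lem:classes}
Let $(\Gamma,X)$ be compressible and let $O\subseteq X$ be nonempty and open. Each element of $H_0(X)$ is the class of a nonempty clopen set $U\subsetneq O$.
\end{lem}
\begin{proof}
Let $V$ be nonempty and clopen. The translates of $W$ cover $X$, so $V$ has a finite clopen partition $V_1,\dots,V_k$ with each piece inside a translate of $W$. Choose $k+1$ disjoint nonempty open subsets of $O$ and move $V_i$ into the $i$th. The union of the moved pieces is a nonempty clopen set $U\subsetneq O$ with $[U]=[V]$.

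It remains to see that the classes of nonempty clopen sets exhaust $H_0(X)$. They generate it. They are also closed under subtraction: if $O$ is clopen above, then $[O]-[V]=[O\setminus U]$.
\end{proof}

\subsection{Acyclic groups}

A group $\Lambda$ is \emph{acyclic} if $H_n(\Lambda,\ZZ)=0$ for $n\ge1$. The following result appears in \cite{CHS}. We include a short proof.

\begin{lem}\label{lem:acyclic}
Each torsion-free amenable group $L$ embeds in an infinite, torsion-free, amenable, acyclic group $\Lambda$.
\end{lem}
\begin{proof}
By \cite[Theorem~1.7]{Var}, a group $\Lambda$ is acyclic if for each finitely generated $M\le\Lambda$ there are homomorphisms $\psi_0,\psi_1\colon M\to\Lambda$, conjugate in $\Lambda$, such that $\psi_1(M)$ commutes with $M$ and $h\psi_1(h)=\psi_0(h)$ for $h\in M$.

Let $D$ be the group of functions $\ZZ\to L$ that are trivial near $-\infty$ and constant near $+\infty$. It is an increasing union of finite powers of $L$. So its semidirect product $L'=D\rtimes\ZZ$ by the shift is countable, torsion-free and amenable. Embed $L$ in $L'$ at coordinate $0$, and let $\psi_k(h)$ be equal to $h$ on $[k,\infty)$ and trivial elsewhere. Then $\psi_0,\psi_1\colon L\to L'$ have the properties above. Take $\Lambda=L\cup L'\cup L''\cup\cdots$.
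\end{proof}

\subsection{Groups acting on trees}

For a countable tree $T$ we write $V$, $E$ and $\partial T$ for the sets of vertices, unoriented edges and ends, and we give $V\sqcup E\sqcup\partial T$ its natural Borel structure. See \cite{Ser} for Bass--Serre theory. The following criterion is a variant of the arguments in \cite[Section~5.2]{BO}.

\begin{lem}\label{lem:treeamen}
Let $\Gamma$ act on a countable tree $T$, freely on $E$. Let $Z$ be a compact metrisable $\Gamma$-space with an equivariant Borel map $\theta\colon Z\to V\sqcup E\sqcup\partial T$. If each vertex stabiliser $\Gamma_v$ acts amenably on $Z$, then so does $\Gamma$.
\end{lem}
\begin{proof}
We construct maps satisfying \eqref{eq:borel}. Fix a vertex $o$ and an equivariant map $\kappa\colon E\to\Gamma$. If $\theta(z)\in E$, let $m_n(z)$ be the point mass at $\kappa(\theta(z))$. This is equivariant.

If $\theta(z)\in\partial T$, let $m_n(z)$ be the average of the point masses at $\kappa(e)$ over the first $n$ edges $e$ of the ray from $o$ to $\theta(z)$. Comparing the rays from $o$ and $go$ to $\theta(gz)$ gives $\|m_n(gz)-g\,m_n(z)\|_1\le2d(o,go)/n$.

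For each orbit of vertices choose a representative $v$, maps $m^v_n\colon Z\to\Prob(\Gamma_v)$ as in \eqref{eq:borel}, and elements $\gamma_u$ with $\gamma_uv=u$ for $u\in\Gamma v$. If $\theta(z)=u$, put $m_n(z)=\gamma_um_n^v(\gamma_u^{-1}z)$. With $y=\gamma_u^{-1}z$ and $h=\gamma_{gu}^{-1}g\gamma_u\in\Gamma_v$, we get
\[
\|m_n(gz)-g\,m_n(z)\|_1=\|m^v_n(hy)-h\,m^v_n(y)\|_1\to0.\qedhere
\]
\end{proof}

\section{An amalgam of Cantor actions}\label{sec:amalgam}

The construction in this section is a tree of compact spaces in the spirit of \cite{Swi}. It is modelled on the reduced free product of $C^*$-algebras amalgamated over a finite-dimensional commutative subalgebra. Proposition~\ref{prp:MV} is a homological counterpart of the exact sequences in \cite{Pim,Has}.

Let $J$ be a nonempty set of positive integers. We start with systems on Cantor sets: a \emph{centre} $(\Gamma_0,X_0)$ and \emph{leaves} $(\Gamma_j,X_j)$ for $j\in J$. For each $j\in J$ we take a nonempty finite set $F_j$ and continuous maps
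\[
p_j\colon X_0\to F_j,\qquad a_j\colon F_j\to X_0,\qquad q_j\colon X_j\to F_j,\qquad b_j\colon F_j\to X_j
\]
with $p_ja_j=q_jb_j=\mathrm{id}$. We require the points $a_j(i)$, for $j\in J$ and $i\in F_j$, to be free and to lie in pairwise distinct $\Gamma_0$-orbits. For each $j$, we require the points $b_j(i)$ to be free and to lie in pairwise distinct $\Gamma_j$-orbits.

Let $\Gamma$ be the free product of the $\Gamma_k$ for $k\in\{0\}\cup J$. Its Bass--Serre tree $T$ has vertex set $\bigsqcup_k\Gamma/\Gamma_k$ and edge set $\Gamma\times J$, where $(\gamma,j)$ joins the \emph{central} vertex $\gamma\Gamma_0$ to $\gamma\Gamma_j$. The action on edges is free.

Write $[\gamma,x]$ for the points of the induced $\Gamma$-space $\Gamma\times_{\Gamma_k}X_k$, so that $[\gamma h,x]=[\gamma,hx]$ for $h\in\Gamma_k$. Each vertex $v=\gamma\Gamma_k$ carries the copy $Z_v=\{[\gamma,x]:x\in X_k\}$ of $X_k$. For an edge $e=(\gamma,j)$ with endpoints $v=\gamma\Gamma_0$ and $w=\gamma\Gamma_j$, put $F_e=F_j$ and
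\begin{align*}
p_{v,e}[\gamma,x]&=p_j(x),& s_{v,e}(i)&=[\gamma,a_j(i)],\\
p_{w,e}[\gamma,x]&=q_j(x),& s_{w,e}(i)&=[\gamma,b_j(i)].
\end{align*}
So whenever $u$ is an endpoint of $e$, we have a map $p_{u,e}\colon Z_u\to F_e$ with section $s_{u,e}$, and these families are equivariant. Let $B_{u,e}=s_{u,e}(F_e)$. Our requirements ensure that
\begin{equation}\label{eq:disjoint}
\text{for each vertex $u$, the sets $B_{u,e}$ are pairwise disjoint.}
\end{equation}

For a subtree $S\subseteq T$, let $Z_S$ be the set of $z\in\prod_{v\in S}Z_v$ such that, for every edge $e=\{v,w\}$ of $S$,
\begin{equation}\label{eq:Z}
p_{v,e}(z_v)=p_{w,e}(z_w),\qquad\text{and}\qquad z_v\in B_{v,e}\ \text{ or }\ z_w\in B_{w,e}.
\end{equation}
These conditions are closed, so $Z:=Z_T$ is compact, metrisable and totally disconnected. The group $\Gamma$ acts on it by $(gz)_{gv}=gz_v$. We call $(\Gamma,Z)$ the \emph{amalgam} of the given data.

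For $x\in Z_v$, define $z=\iota_v(x)\in Z$ recursively. Put $z_v=x$, and put $z_w=s_{w,e}(p_{u,e}(z_u))$ whenever $e=\{u,w\}$ with $u$ nearer to $v$ than $w$ is. Each $\iota_v$ is continuous and injective, and $g\iota_v(x)=\iota_{gv}(gx)$. Directly from the recursion,
\begin{equation}\label{eq:glue}
\iota_v(s_{v,e}(i))=\iota_w(s_{w,e}(i))\qquad\text{for $e=\{v,w\}$ and $i\in F_e$.}
\end{equation}

\begin{lem}\label{lem:shape}
Let $S$ be a subtree of $T$.
\begin{enumerate}
\item\label{it:rigid} Let $z\in Z_S$, and let $e$ be an edge of $S$ at $v$ with $z_v\notin B_{v,e}$. Then $z$ agrees with $\iota_v(z_v)$ at all vertices of $S$ that $e$ separates from $v$.
\item\label{it:leaf} Let $S'$ be obtained from $S$ by adding an edge $e=\{v,w\}$ with $v\in S$ and $w\notin S$. Put $p(y)=p_{v,e}(y_v)$ for $y\in Z_S$, and put $\sigma(i)=\iota_v(s_{v,e}(i))|_S$, $q=p_{w,e}$ and $s=s_{w,e}$. Then
\[
Z_{S'}=\{(y,sp(y)):y\in Z_S\}\cup\{(\sigma q(x),x):x\in Z_w\}.
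\]
\item\label{it:dense} The set $\bigcup_v\iota_v(Z_v)$ is dense in $Z$.
\end{enumerate}
\end{lem}
\begin{proof}
For (\ref{it:rigid}), let $w$ be the other endpoint of $e$. Condition \eqref{eq:Z} forces $z_w=s_{w,e}(p_{v,e}(z_v))$. By \eqref{eq:disjoint}, $z_w\notin B_{w,e'}$ for every other edge $e'$ at $w$, so we can continue by induction on the distance from $v$.

For (\ref{it:leaf}), a pair $(y,x)\in Z_S\times Z_w$ lies in $Z_{S'}$ exactly when $p(y)$ and $q(x)$ have a common value $i$ and either $x=s(i)$ or $y_v=s_{v,e}(i)$. By \eqref{eq:disjoint} and (\ref{it:rigid}), the last condition is equivalent to $y=\sigma(i)$.

Induction using (\ref{it:leaf}) gives $Z_S=\bigcup_{v\in S}\iota_v(Z_v)|_S$ for finite $S$, and (\ref{it:dense}) follows.
\end{proof}

\subsection{Structural properties of the amalgam}

Fix $z\in Z$. Call an edge $e$ at $v$ the \emph{exit} of $v$ if $z_v\in B_{v,e}$. A vertex has at most one exit by \eqref{eq:disjoint}, and each edge is the exit of at least one endpoint by \eqref{eq:Z}. Start at any vertex and follow exits. We either reach a vertex with no exit, or reach an edge that is the exit of both endpoints, or travel along a ray to an end. Adjacent starting vertices give the same outcome, since the path from one passes through the other. So the outcome depends only on $z$, and we obtain a map
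\[
\theta\colon Z\to V\sqcup E\sqcup\partial T.
\]
It is equivariant, and it is Borel because each condition $z_v\in B_{v,e}$ is closed.

\begin{prp}\label{prp:amalgam}
The amalgam $(\Gamma,Z)$ is a system. It is compressible if every leaf is minimal and $\bigcup_j\Gamma_0a_j(F_j)$ is dense in $X_0$.
\end{prp}
\begin{proof}
A free product of torsion-free groups is torsion-free. Each $\Gamma_v$ acts amenably on $Z_v$, and hence on $Z$. So Lemma~\ref{lem:treeamen} shows that $(\Gamma,Z)$ is a system.

Now assume the extra hypotheses. For a noncentral vertex $w$ and $x\in Z_w$, put $D_x=\{z\in Z:z_w=x\}$. The group $\Gamma_w$ is infinite, so there are distinct $g_n\in\Gamma_w$ such that $g_nx$ converges, say to $x'$. We claim that
\begin{equation}\label{eq:shrink}
\text{each neighbourhood of $\iota_w(x')$ contains $g_nD_x$ for large $n$.}
\end{equation}
For an edge $e$ at $w$ the edges $g_n^{-1}e$ are distinct, so by \eqref{eq:disjoint} we have $g_nx\in B_{w,e}$ for at most one $n$. By Lemma~\ref{lem:shape}(\ref{it:rigid}), on any given finite set of vertices all points of $g_nD_x=D_{g_nx}$ agree with $\iota_w(g_nx)$ once $n$ is large. Since $\iota_w(g_nx)\to\iota_w(x')$, the claim follows.

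Let $C\subseteq Z$ be closed, invariant and nonempty. For each noncentral $w$, \eqref{eq:shrink} shows that $C$ meets $\iota_w(Z_w)$. As $\Gamma_w$ acts minimally on $Z_w$, it contains $\iota_w(Z_w)$. If $v$ is central, \eqref{eq:glue} now shows that $C$ contains $\iota_v(\bigcup_eB_{v,e})$, which is dense in $\iota_v(Z_v)$ by hypothesis. So $C=Z$ by Lemma~\ref{lem:shape}(\ref{it:dense}). Thus the action is minimal, and since $Z$ is infinite it is a Cantor set. The point \eqref{eq:glue} is sent by $\theta$ to the edge $e$, so it is free. Its orbit is dense, so the action is topologically free.

Finally, fix an edge $e=\{v,w\}$ with $v$ central, and fix $i\in F_e$. The open set
\[
W=\{z\in Z:p_{v,e}(z_v)=i,\ z_v\ne s_{v,e}(i)\}
\]
is nonempty because $Z_v$ has no isolated points. By \eqref{eq:Z} it lies in $D_x$ for $x=s_{w,e}(i)$. Every nonempty open set contains a translate of $\iota_w(x')$, and hence, by \eqref{eq:shrink}, a translate of $W$.
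\end{proof}

\begin{prp}\label{prp:MV}
We have $H_n(Z)\cong\bigoplus_kH_n(X_k)$ for $n\ge2$, and there is an exact sequence
\[
0\to\bigoplus_kH_1(X_k)\to H_1(Z)\to\bigoplus_{j\in J}\ZZ^{F_j}\xrightarrow{\ \partial\ }\bigoplus_kH_0(X_k)\to H_0(Z)\to0,
\]
where $k$ ranges over $\{0\}\cup J$. The map $\partial$ sends the basis vector at $i\in F_j$ to $[p_j^{-1}(i)]-[q_j^{-1}(i)]$, and each $[X_k]$ is sent to $[Z]$.
\end{prp}
\begin{proof}
In the notation of Lemma~\ref{lem:shape}(\ref{it:leaf}), consider
\begin{equation}\label{eq:step}
0\to\ZZ^{F_e}\to C(Z_S,\ZZ)\oplus C(Z_w,\ZZ)\to C(Z_{S'},\ZZ)\to0.
\end{equation}
The first map is $\eta\mapsto(\eta p,-\eta q)$, and is injective. The second sends $(\phi,\psi)$ to the function $\phi(y)+\psi(x)$. It is surjective because, for $(y,x)\in Z_{S'}$ and any $f$,
\[
f(y,x)=f(y,sp(y))+f(\sigma q(x),x)-f(\sigma q(x),sq(x)).
\]
If $(\phi,\psi)$ is in its kernel, then $\phi=-\psi sp$ and $\psi=-\phi\sigma q=\psi sq$, so $(\phi,\psi)$ is the image of $\eta=-\psi s$. Hence \eqref{eq:step} is exact.

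By induction on the number of edges, for each finite subtree $S$ the sequence
\[
0\to\bigoplus_{e\subseteq S}\ZZ^{F_e}\to\bigoplus_{v\in S}C(Z_v,\ZZ)\to C(Z_S,\ZZ)\to0
\]
is exact. Here $\eta\in\ZZ^{F_e}$ is sent to $\eta p_{v,e}-\eta p_{w,e}$, where $v$ is the central endpoint of $e=\{v,w\}$. Since $Z$ is the inverse limit of the $Z_S$, taking direct limits gives the same exact sequence for $S=T$. It is a sequence of $\Gamma$-modules, namely
\[
0\to\ZZ\Gamma\otimes\bigoplus_j\ZZ^{F_j}\to\bigoplus_k\ZZ\Gamma\otimes_{\ZZ\Gamma_k}C(X_k,\ZZ)\to C(Z,\ZZ)\to0.
\]
The first module is free. The result follows from the long exact sequence and Shapiro's lemma.
\end{proof}

\section{Realising the homology of a point}\label{sec:Y}

Fix an infinite, torsion-free, amenable, acyclic group $\Lambda$, and put $\Pi=\Lambda*\Lambda$ and $\Sigma=\Pi*\Pi$. We begin with the usual compactification of the Bass--Serre tree of $\Pi$; see \cite[Section~5.2]{BO}.

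\begin{lem}\label{lem:K}
There are a compressible system $(\Pi,K)$ and a clopen set $D\subseteq K$ such that $H_0(K)$ is free abelian with basis $[K],[D]$, and $H_n(K)=0$ for $n\ge1$.
\end{lem}
\begin{proof}
The group $\Pi$ acts freely and transitively on the edges of its Bass--Serre tree, and every vertex has infinite valence. Let $K$ be the set of vertices and ends. The nearest-point maps onto finite subtrees identify $K$ with the inverse limit of their vertex sets. This makes $K$ a compact, metrisable, totally disconnected $\Pi$-space. Vertex stabilisers are amenable, so the action is amenable by Lemma~\ref{lem:treeamen}.

Each edge cuts $K$ into two clopen half-trees. Let $D$ be one half-tree. Since valences are infinite, every nonempty open set contains a half-tree, and so $K$ is a Cantor set. Every half-tree contains translates of both $D$ and $K\setminus D$. Hence the action is minimal, and we may take $W=D$. A nontrivial element of $\Pi$ fixes either one vertex and no end, or two ends and no vertex. So only countably many points fail to be free, and the system is compressible.

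An integer-valued function on the vertices of a finite tree is determined by its value at one vertex and its jumps across the edges, and these may be chosen freely. It follows that $1_K$ and the $1_{gD}$, for $g\in\Pi$, form a basis of $C(K,\ZZ)$. Thus $C(K,\ZZ)\cong\ZZ\oplus\ZZ\Pi$ as a $\Pi$-module. A free product of acyclic groups is acyclic, so the homology is as stated.
\end{proof}

We now amalgamate two copies of $K$ over three points. This kills the classes $[D]$, and the three points leave enough room to produce an element without fixed points.

\begin{prp}\label{prp:Y}
There are a compressible acyclic system $(\Sigma,Y)$ and an element $t\in\Sigma$ that fixes no point of $Y$.
\end{prp}
\begin{proof}
Let $F=\ZZ/3\ZZ$ and fix $g\in\Pi\setminus\{1\}$. Take three free points of $K$ in distinct orbits, and apply Lemma~\ref{lem:classes} to small neighbourhoods of them. We obtain nonempty clopen sets $N_i$, for $i\in F$, with $[N_i]=0$, such that the nine sets $g^mN_i$ with $|m|\le1$ are pairwise disjoint and each lies in $D$ or in $K\setminus D$. Let $R$ be their union. Define continuous maps $p,q\colon K\to F$ by the following table of values:
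\[
\begin{array}{c|cccc}
 & D\setminus R & K\setminus(D\cup R) & N_i & gN_i\cup g^{-1}N_i\\ \hline
p & 0 & 2 & i & i+1\\
q & 1 & 2 & i & i
\end{array}
\]
Choose free points $a(i)\in N_i$ in distinct orbits. Let $(\Sigma,Y)$ be the amalgam with $J=\{1\}$, with copies of $(\Pi,K)$ as centre and leaf, and with $p_1=p$, $q_1=q$ and $a_1=b_1=a$. It is compressible by Proposition~\ref{prp:amalgam}.

Write $u=[K]$ and $d=[D]$. All nine sets $g^mN_i$ have class zero. So the map $\partial\colon\ZZ^F\to H_0(K)\oplus H_0(K)$ sends the basis vectors to
\[
(d,0),\qquad(0,-d),\qquad(u-d,\,d-u).
\]
Together with $(u,0)$, these form a basis of $H_0(K)\oplus H_0(K)$. By Proposition~\ref{prp:MV}, the system $(\Sigma,Y)$ is acyclic.

Let $g_0\in\Gamma_0$ and $g_1\in\Gamma_1$ be the two copies of $g$, and put $t=g_0g_1$. Identify the edges of the tree with $\Sigma$. The element $t$ translates along an axis containing the consecutive edges $1$, $g_0$ and $t$. The first two meet at $v=\Gamma_0$, and the last two meet at $w=g_0\Gamma_1$.

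Suppose that $tz=z$. Then $t$ fixes $\theta(z)$, so $\theta(z)$ is one of the two ends of the axis, and every exit points towards it. For an edge $\gamma$, let $c(\gamma)\in F$ be the common value in \eqref{eq:Z}. Since $tz=z$, we have $c(t)=c(1)$.

If the exits of $v$ and $w$ are $g_0$ and $t$, then
\[
z_v=[g_0,a(c(g_0))]=[1,g\,a(c(g_0))],\qquad z_w=[t,a(c(t))]=[g_0,g\,a(c(t))].
\]
Applying $p$ and $q$ gives $c(1)=c(g_0)+1$ and $c(g_0)=c(t)$. Otherwise the exits of $v$ and $w$ are $1$ and $g_0$, and
\[
z_v=[1,a(c(1))]=[g_0,g^{-1}a(c(1))],\qquad z_w=[g_0,a(c(g_0))]=[t,g^{-1}a(c(g_0))].
\]
This gives $c(g_0)=c(1)+1$ and $c(t)=c(g_0)$. Both cases contradict $c(t)=c(1)$.
\end{proof}

\section{A twisted power of actions}\label{sec:free}

We keep $(\Sigma,Y)$ and $t$ fixed from now on. Let $(\Gamma,X)$ be a system with $\Gamma$ nontrivial. Each $g\in\Gamma\setminus\{1\}$ generates an infinite cyclic group, which acts on $Y$ through $g\mapsto t$. We co-induce all of these actions to $\Gamma$, and adjoin a copy of $\Sigma$ for each copy of $Y$.

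In detail, let
\[
I=\bigsqcup_{g\in\Gamma\setminus\{1\}}\Gamma/\langle g\rangle,\qquad N=\bigoplus_{i\in I}\Sigma.
\]
Choose a representative $r(i)\in\Gamma$ of each coset $i\in I$, with trivial cosets represented by $1$. For $\gamma\in\Gamma$ and $i$ in the component indexed by $g$, define $c(\gamma,i)\in\ZZ$ by $\gamma r(i)=r(\gamma i)g^{c(\gamma,i)}$. Then $c(\gamma\gamma',i)=c(\gamma,\gamma'i)+c(\gamma',i)$. So the formulas
\[
(\gamma y)_{\gamma i}=t^{c(\gamma,i)}y_i,\qquad(\gamma\cdot\sigma)_{\gamma i}=t^{c(\gamma,i)}\sigma_it^{-c(\gamma,i)}
\]
define actions of $\Gamma$ on the space $Y^I$ and on the group $N$. For the coordinatewise action of $N$ on $Y^I$ we have $\gamma(\sigma y)=(\gamma\cdot\sigma)(\gamma y)$. Hence $\Gamma^+:=N\rtimes\Gamma$ acts on $X^+:=X\times Y^I$ by
\[
(\sigma\gamma)(x,y)=(\gamma x,\sigma(\gamma y)).
\]
The group $\Gamma^+$ does not depend on $X$.

\begin{prp}\label{prp:plus}
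The pair $(\Gamma^+,X^+)$ is a contracting system that extends $(\Gamma,X)$. Moreover,
\begin{enumerate}
\item\label{it:hom} the map $H_*(X)\to H_*(X^+)$ is an isomorphism;
\item\label{it:fpf} no element of $\Gamma\setminus\{1\}$ has a fixed point in $X^+$; and
\item\label{it:min} if $(\Gamma,X)$ is minimal, then so is $(\Gamma^+,X^+)$.
\end{enumerate}
\end{prp}
\begin{proof}
By \eqref{eq:kunneth} and Lemma~\ref{lem:limit}, $(N,Y^I)$ is a minimal acyclic system. The group $\Gamma^+$ is torsion-free because $N$ and $\Gamma$ are. The algebra $B=C(Y^I)\rtimes_rN$ is nuclear, and hence so is
\[
C(X^+)\rtimes_r\Gamma^+\cong(C(X)\otimes B)\rtimes_r\Gamma.
\]
So $(\Gamma^+,X^+)$ is a system, and the projection onto $X$ makes it an extension.

Since $Y$ is compressible, there are a clopen set $U\subseteq Y$ and $\sigma\in\Sigma$ with $\sigma U\subsetneq U$; any nonempty clopen subset of $W$ will do. A nonempty open subset of $X^+$ contains a nonempty clopen box that leaves some coordinate $i\in I$ unrestricted. Imposing $y_i\in U$ gives a clopen set that the $i$th copy of $\sigma$ maps properly into itself. So the system is contracting.

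For (\ref{it:hom}), note that $N$ acts trivially on the free abelian group $C(X,\ZZ)$, so
\[
H_q(N,C(X^+,\ZZ))\cong C(X,\ZZ)\otimes H_q(N,C(Y^I,\ZZ)).
\]
This vanishes for $q\ge1$, and $f\mapsto[f\otimes1]$ is an isomorphism of $\Gamma$-modules from $C(X,\ZZ)$ onto $M:=H_0(N,C(X^+,\ZZ))$. By the Lyndon--Hochschild--Serre spectral sequence, the natural map $H_*(X^+)\to H_*(\Gamma,M)$ is an isomorphism. Its composite with $H_*(X)\to H_*(X^+)$ is induced by $C(X,\ZZ)\cong M$, so is also an isomorphism. This proves (\ref{it:hom}).

For (\ref{it:fpf}), let $g\ne1$ and let $i$ be the trivial coset in the component indexed by $g$. Then $gi=i$ and $c(g,i)=1$, so $(gy)_i=ty_i\ne y_i$ for every $y$.

For (\ref{it:min}), a closed $N$-invariant subset of $X^+$ has the form $C\times Y^I$ with $C$ closed. If it is $\Gamma$-invariant, then so is $C$.
\end{proof}

Iterating this construction removes all isotropy.

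\begin{thm}\label{thm:free}
Every nontrivial torsion-free group $\Gamma$ is contained in a torsion-free group $\widehat\Gamma$ with the following property. Each minimal system $(\Gamma,X)$ has a free, minimal, contracting extension $(\widehat\Gamma,\widehat X)$ on a Cantor set such that $H_*(X)\to H_*(\widehat X)$ is an isomorphism.
\end{thm}
\begin{proof}
Put $(\Gamma_1,X_1)=(\Gamma^+,X^+)$ and $(\Gamma_{n+1},X_{n+1})=(\Gamma_n^+,X_n^+)$, and let $(\widehat\Gamma,\widehat X)$ be the limit. The group $\widehat\Gamma$ does not depend on $X$. Lemma~\ref{lem:limit} and Proposition~\ref{prp:plus} show that the limit is a minimal contracting system with the required homology. A nontrivial element of $\widehat\Gamma$ lies in some $\Gamma_n$. It has no fixed point in $X_{n+1}$, and so none in $\widehat X$. Finally, $\widehat X$ is infinite and minimal, so it is a Cantor set.
\end{proof}

Applied to $(\Sigma,Y)$ itself, this theorem and Lemma~\ref{lem:HK} already give a free Cantor action whose crossed product is a UCT Kirchberg algebra with the pointed $K$-theory of $\OO_\infty$.

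\section{Examples with prescribed homology}\label{sec:homology}

\begin{thm}\label{thm:homology}
Let $L$ be a torsion-free amenable group. There is a torsion-free group $\Theta\supseteq L$ with the following property. For all countable abelian groups $M_0,M_1,M_2,\dots$ and every $u\in M_0$, there is a free, minimal, contracting system $(\Theta,X)$ on a Cantor set such that
\[
(H_0(X),[X])\cong(M_0,u)\qquad\text{and}\qquad H_n(X)\cong M_n\quad\text{for all $n\ge1$.}
\]
\end{thm}

The proof needs two lemmas. Choose $\Lambda\supseteq L$ by Lemma~\ref{lem:acyclic}, and let $(\Sigma,Y)$ be the resulting system of Proposition~\ref{prp:Y}. Let $\Delta$ be the free product of countably infinitely many copies of $\Sigma$. In both lemmas $J=\{1,2,\dots\}$.

\begin{lem}\label{lem:relations}
Let $\rho\colon\bigoplus_J\ZZ\to C(\Omega,\ZZ)$ be a homomorphism. There is a compressible system $(\Delta,Z)$ such that
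\[
(H_0(Z),[Z])\cong(\coker\rho,[1_\Omega]),\qquad H_1(Z)\cong\ker\rho,\qquad H_n(Z)=0\quad\text{for $n\ge2$.}
\]
\end{lem}
\begin{proof}
For the centre take $X_0=Y\times\Omega$, with $\Sigma$ acting trivially on $\Omega$. This system is topologically free. By \eqref{eq:kunneth}, its homology is $C(\Omega,\ZZ)$ in degree zero and vanishes in other degrees, and $[X_0]=1_\Omega$. For every leaf take a copy of $(\Sigma,Y)$.

Write the image of the $j$th basis vector as $\rho(e_j)=\sum_lm_l1_{\Omega_l}$ for a finite clopen partition $(\Omega_l)$ of $\Omega$. By Lemma~\ref{lem:classes} there are nonempty proper clopen sets $Y_l\subseteq Y$ with $[Y_l]=m_l[Y]$. Then $U_j=\bigsqcup_lY_l\times\Omega_l$ is a nonempty proper clopen subset of $X_0$ with class $\rho(e_j)$. Choose also a nonempty proper clopen set $O\subseteq Y$ with $[O]=0$.

Put $F_j=\{0,1\}$, $p_j=1_{U_j}$ and $q_j=1_O$. Choose sections as in Section~\ref{sec:amalgam}, with one of the two points of $a_j(F_j)$ in the $j$th member of a base of nonempty open sets for $X_0$. The amalgam has group $\Sigma*\Delta\cong\Delta$, and is compressible by Proposition~\ref{prp:amalgam}.

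In the basis $1_{\{1\}},1_{F_j}$ of $\ZZ^{F_j}$, the map $\partial$ is given by $1_{\{1\}}\mapsto\rho(e_j)$ and $1_{F_j}\mapsto[X_0]-[X_j]$. The elements $[X_0]-[X_j]$ form a basis for a complement of $H_0(X_0)$ in $\bigoplus_kH_0(X_k)$. So $\partial$ is the direct sum of $\rho$ and an isomorphism, and Proposition~\ref{prp:MV} gives the result.
\end{proof}

\begin{lem}\label{lem:wedge}
Let $(\Gamma_0,X_0)$ be a topologically free system on a Cantor set. For $j\in J$, let $(\Gamma_j,X_j)$ be a compressible system such that $H_0(X_j)$ is infinite cyclic with generator $[X_j]$. Then there is a compressible system $(\freeprod_{k\ge0}\Gamma_k,Z)$ such that
\[
(H_0(Z),[Z])\cong(H_0(X_0),[X_0])\qquad\text{and}\qquad H_n(Z)\cong\bigoplus_{k\ge0}H_n(X_k)\quad\text{for $n\ge1$.}
\]
\end{lem}
\begin{proof}
Form the amalgam in which each $F_j$ is a singleton and $a_j$ takes its value in the $j$th member of a base of nonempty open sets for $X_0$. The map $\partial$ sends the $j$th generator to $[X_0]-[X_j]$, so it is injective with cokernel $H_0(X_0)$. Apply Propositions \ref{prp:amalgam} and~\ref{prp:MV}.
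\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homology}]
The group $C(\Omega,\ZZ)$ has a countably infinite basis containing $1_\Omega$. Given a countable abelian group $M$ and $m\in M$, choose a surjection $C(\Omega,\ZZ)\to M$ that sends $1_\Omega$ to $m$ and kills infinitely many basis elements. Its kernel is free of countably infinite rank. Apply Lemma~\ref{lem:relations} with $\rho$ an isomorphism onto this kernel. We obtain a compressible system $(\Delta,P_{M,m})$ whose homology is $M$, concentrated in degree zero, with $[P_{M,m}]=m$.

Now apply the same lemma with $\rho$ surjective and $\ker\rho\cong\ZZ$. We obtain a compressible system $(\Delta,Q)$ whose homology is $\ZZ$, concentrated in degree one.

For $n\ge1$, let $\Delta^{n+1}$ act coordinatewise on both parts of the Cantor set
\[
R_n=\big(P_{M_n,0}\times Q^n\big)\sqcup\big(P_{\ZZ,1}\big)^{n+1}.
\]
This is a topologically free system. By \eqref{eq:kunneth}, the homology of the first part is $M_n$, concentrated in degree $n$, and the second part is acyclic. So $H_0(R_n)$ is infinite cyclic with generator $[R_n]$, we have $H_n(R_n)\cong M_n$, and all other homology groups vanish. Lemma~\ref{lem:wedge}, with centre $R_n$ and every leaf equal to $Y$, gives a compressible system $(\Delta^{n+1}*\Delta,R_n')$ with the same properties.

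Apply Lemma~\ref{lem:wedge} once more, with centre $P_{M_0,u}$ and leaves $R'_1,R'_2,\dots$. The result is a minimal system with the required homology and the required class of the whole space. Its group is
\[
\Gamma=\Delta*\freeprod_{n\ge1}\big(\Delta^{n+1}*\Delta\big),
\]
which contains $L$ and does not depend on the $M_n$ or on $u$. Theorem~\ref{thm:free} finishes the proof, with $\Theta=\widehat\Gamma$.
\end{proof}

\section{Kirchberg algebras from free actions}\label{sec:kirchberg}

We can now prove the main result. The group $L$ in the statement may be taken to be trivial; it is needed only for Corollary~\ref{cor:many}.

\begin{thm}\label{thm:main}
Let $L$ be a countable torsion-free amenable group. There is a countable torsion-free group $\Gamma\supseteq L$ with the following property. For each UCT Kirchberg algebra $A$ there is a free, minimal, amenable action of $\Gamma$ on a space $X$ such that
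\[
A\cong C_0(X)\rtimes\Gamma,
\]
where $X\cong\Omega$ if $A$ is unital and $X\cong\Omega\times\NN$ otherwise. The action can be chosen so that $L$ preserves a nonempty compact open set.

In particular, every UCT Kirchberg algebra is the $C^*$-algebra of a second-countable, Hausdorff, amenable, minimal, principal, ample groupoid.
\end{thm}
\begin{proof}
Let $\Theta$ be as in Theorem~\ref{thm:homology}. Put $\Gamma=\Theta\times\Theta$, with $L$ in the first factor. Apply Theorem~\ref{thm:homology} with $M_0=K_0(A)$, $M_1=K_1(A)$ and $M_n=0$ for $n\ge2$. Take $u=[1_A]$ if $A$ is unital and $u=0$ otherwise. Call the resulting system $(\Theta,X_A)$.

Suppose that $A$ is unital. Theorem~\ref{thm:homology} also provides a free, minimal, acyclic system $(\Theta,X')$. The product system $(\Gamma,X_A\times X')$ is free, minimal and contracting, so its crossed product is a unital UCT Kirchberg algebra. By \eqref{eq:kunneth} and Lemma~\ref{lem:HK}, this algebra has invariant $(K_0(A),[1_A],K_1(A))$. It is therefore isomorphic to $A$ by the Kirchberg--Phillips theorem \cite{Kir,Phi}; see \cite[Theorem~8.4.1]{Ror}.

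Suppose that $A$ is nonunital, and hence stable by Zhang's dichotomy \cite[Proposition~4.1.3]{Ror}. Let $X=X_A\times\Theta$, with the second copy of $\Theta$ acting on itself by translation. This action of $\Gamma$ is free, minimal and amenable, and $L$ preserves $X_A\times\{1\}$. The crossed product is $(C(X_A)\rtimes\Theta)\otimes\Kk(\ell^2(\Theta))$. By Lemma~\ref{lem:HK}, this is a stable UCT Kirchberg algebra with the $K$-groups of $A$, so it is isomorphic to $A$.

For the last statement, take the groupoid $\Gamma\ltimes X$.
\end{proof}

If $\Gg$ is a second-countable, Hausdorff, principal, ample groupoid, then $C_0(\Gg^{(0)})$ is a $C^*$-diagonal in $C^*_r(\Gg)$, and this inclusion determines $\Gg$ up to isomorphism \cite{Kum,Ren08}. Two diagonals of $A$ are \emph{conjugate} if an automorphism of $A$ carries one onto the other.

\begin{cor}\label{cor:many}
Every UCT Kirchberg algebra $A$ has continuum many pairwise nonconjugate $C^*$-diagonals, with spectrum $\Omega$ if $A$ is unital and $\Omega\times\NN$ otherwise.
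\end{cor}
\begin{proof}
We use a family of soluble groups of the kind introduced by Hall \cite{Hall}. For a set $S$ of positive integers, make $\ZZ\times\bigoplus_\ZZ\ZZ$ into a group by
\[
(m,x)(n,y)=\Big(m+n+\sum_{j-i\in S}x_iy_j,\ x+y\Big).
\]
The shift $\tau$ of the second coordinate is an automorphism. Let $L_S$ be the semidirect product by $\langle\tau\rangle\cong\ZZ$. It is torsion-free and soluble. Put $a=(0,\delta_0)$. For $n\ge1$,
\begin{equation}\label{eq:detect}
n\in S\iff\text{$a$ does not commute with $\tau^na\tau^{-n}$.}
\end{equation}

Let $\Gg_S$ be a groupoid model for $A$ given by Theorem~\ref{thm:main} with $L=L_S$. If $U$ is a nonempty compact open set preserved by $L_S$, then $\gamma\mapsto\{\gamma\}\times U$ embeds $L_S$ in the inverse semigroup of compact open bisections of $\Gg_S$. This semigroup is countable, and is an isomorphism invariant of the groupoid. By \eqref{eq:detect}, the images of $a$ and $\tau$ under an embedding determine $S$. So a countable inverse semigroup contains a copy of $L_S$ for only countably many $S$. The groupoids $\Gg_S$ therefore fall into continuum many isomorphism classes, and distinct classes give nonconjugate diagonals.
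\end{proof}

Let $\Pp$ be the transformation groupoid of the contracting system constructed for $A=\OO_\infty$ in the proof of Theorem~\ref{thm:main}. An ordinary product with $\Pp$ has all the properties obtained for the twisted product in \cite[Theorem~5.5]{BCSS}, and requires no automorphism of $G$.

\begin{cor}\label{cor:BCSS}
Let $G$ be an \'etale groupoid that is locally compact, Hausdorff, second countable and amenable. Then $G\times\Pp$ has the same properties, and the canonical inclusion $C^*(G)\to C^*(G\times\Pp)$ is a $KK$-equivalence. If $G$ is principal, or minimal, then so is $G\times\Pp$. If $G$ is ample, then $G\times\Pp$ is ample and locally contracting.
\end{cor}
\begin{proof}
The inclusion is the map $a\mapsto a\otimes1$ into $C^*(G)\otimes\OO_\infty$, and $\CC\to\OO_\infty$ is a $KK$-equivalence. Apart from local contraction, each listed property holds for $\Pp$ and passes to products. If $G$ is ample, each nonempty open set of units contains a set $V\times U$, where $V$ is nonempty, compact and open, and $U$ is clopen with $gU\subsetneq U$ for some $g$. The bisection $V\times(\{g\}\times U)$ maps $V\times U$ properly into itself.
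\end{proof}

\begin{rmk}
The group in Theorem~\ref{thm:main} cannot be an arbitrary nonamenable exact group. For a free group, the Pimsner--Voiculescu sequence shows that $K_1$ of a Cantor crossed product is torsion-free. Our group is not finitely generated and contains $\ZZ^n$ for every $n$. We do not know whether a finitely generated group, or one of finite asymptotic dimension, can serve for all $A$.
\end{rmk}

\end{document}
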